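\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\m}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dd}{\,{\rm d}}

\title[$W^{s,p}$-harmonic maps]{Monotonicity and partial regularity for manifold constrained $W^{s,p}$-harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{35R11, 58E20, 49N60}
\keywords{Regularity, manifold constrained problems, fractional $p$-Laplacian, monotonicity formula}

\begin{abstract}
We prove partial regularity for minimizers of the $W^{s,p}$-energy with values in any closed manifold and, for $1<p\le 2$, a monotonicity formula and the optimal bound on the dimension of the singular set.
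\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
In this paper we study the singularities of maps $u\colon\R^n\to\m$, with values in a closed submanifold of $\R^N$, that minimize the Gagliardo energy
\begin{equation}\label{en}
w\mapsto \E(w,U):=\iint_{(\R^n\times\R^n)\setminus(U^c\times U^c)}\frac{|w(x)-w(y)|^p}{|x-y|^{n+sp}}\dd x\dd y
\end{equation}
on every open set $U\Subset\Omega$. Our main result is that, for $1<p\le2$, the singular set has Hausdorff dimension at most $n-[sp]-1$, where $[\,\cdot\,]$ is the integer part, and that this bound is attained. The first step holds for every $p>1$ and needs no assumption on the topology of $\m$.

\begin{theorem}\label{t1}
Assume \eqref{as} and \eqref{am}, and let $u$ be a minimizer of \eqref{en} in $\Omega$. There are $\beta\equiv\beta(\texttt{data})>0$ and a relatively closed set $\Sigma(u)\subset\Omega$ such that $u\in C^{0,\beta}_{loc}(\Omega\setminus\Sigma(u),\m)$ and $\Ha^{n-sp}(\Sigma(u))=0$.
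\end{theorem}

For $p\le2$ we establish a monotonicity formula for \eqref{en}, see Lemma \ref{mono}. It leads to the optimal estimate.

\begin{theorem}\label{t2}
In the setting of Theorem \ref{t1}, let $1<p\le2$.
\begin{itemize}
\item[(i)] If $x_0\in\Omega$ and $r_j\to0$, a subsequence of $u(x_0+r_j\,\cdot)$ converges to a minimizer in $\R^n$ which is homogeneous of degree zero.
\item[(ii)] $\Omega\setminus\Sigma(u)$ is the largest open subset of $\Omega$ on which $u$ is continuous, and
\[
\dim_{\Ha}\Sigma(u)\le n-[sp]-1 .
\]
If $n=[sp]+1$, then $\Sigma(u)$ is locally finite.
\item[(iii)] For all such $n,s,p$ there is a minimizer $u$ in $\R^n$, with values in $\mathbb S^{[sp]}$, for which $\Ha^{n-[sp]-1}(\Sigma(u))>0$.
\end{itemize}
\end{theorem}

The monotonicity formula holds for all critical points, and in that generality the restriction $p\le2$ cannot be relaxed.

\begin{theorem}\label{t3}
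Let $p>2$ and $sp<1$. There are a closed manifold $\m$ and a map $u\colon\R\to\m$, critical for \eqref{en} under both outer and inner variations, such that $u(\lambda\,\cdot)=u$ for some $\lambda>1$, while no blow-up of $u$ at the origin is homogeneous.
\end{theorem}

For this map any scale invariant density is periodic in $\log r$. If it is monotone, it is constant, and so it cannot detect homogeneity. We do not claim that the map is a minimizer, and we do not decide whether Theorem \ref{t2} extends to $p>2$.

We now describe what was known. For the local energy $\int|Dw|^p\dd x$, the bound $n-[p]-1$ is due to Schoen and Uhlenbeck \cite{SU} when $p=2$, and to Hardt and Lin \cite{HL}, Fuchs \cite{Fu} and Luckhaus \cite{Lu} in general. The fractional theory began with Da Lio and Rivi\`ere \cite{DR} in the critical case $sp=n$, which was studied for $p\ne2$ in \cite{Sc,MaS}. In the range $sp<n$, where singularities occur, most results concern $p=2$, see \cite{MiS,MSY,Ro,MPS}. The reason is that the extension of Caffarelli and Silvestre \cite{CS} then makes the problem local and provides a monotonicity formula, as it does for nonlocal minimal surfaces \cite{CRS}. For $p\ne2$ the closest work we know is that of Vincent \cite{Vi}. It treats targets with sufficiently simple topology, obtains a singular set of dimension less than $n-sp$, and records that no monotonicity formula is known. To our knowledge, the formula for $p<2$, the optimal dimension, and partial regularity for arbitrary targets when $p\neq 2$ are all new.

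Our first step takes a cue from the work of Chlebicka, De Filippis and Koch \cite{CDK} on the $p(x)$-energy, where monotonicity is also unavailable at the outset. They obtain the Caccioppoli inequality and compactness from minimality alone, by correcting a linear interpolation with a singular retraction in generic position, a device of \cite{HL}. Monotonicity is proved afterwards, for an auxiliary energy, and serves only to make blow-ups homogeneous. Three ingredients allow us to do the same for \eqref{en}. First, we let the singular retraction act on the domain, as in \cite{Lu,BM}, and control it through a chain rule for the Gagliardo energy. This removes all topological assumptions; for a gluing lemma in the critical case see \cite{MaS}. Second, we prove a H\"older estimate for the fractional $p$-Laplace \emph{system}. Third, we find the auxiliary energy through a theorem of Schoenberg \cite{Sb}: if $p\le2$, then $|a-b|^p$ is a squared Hilbertian distance. Thus \eqref{en} is a \emph{quadratic} energy of order $sp/2$ for maps into a snowflaked copy of $\m$. That copy is not smooth, but inner variations use no smoothness of the target.

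\subsubsection*{Organization of the paper}
Section \ref{pre} fixes notation and assumptions, recalls some classical facts and constructs the comparison maps. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections \ref{partial}, \ref{sing} and \ref{super} respectively.

\section{Preliminaries}\label{pre}
\subsection{Notation}
We put $\theta:=sp$ and $\ell:=[\theta]$. The letter $c$ denotes a positive constant that may change from line to line and, unless otherwise indicated, depends only on $\texttt{data}:=(n,N,s,p,\m)$. We write $B_r(x_0)$ for open balls and $Q_r(x_0):=\{|x-x_0|_\infty<r\}$ for cubes, omitting $x_0=0$. Maps are identified with Borel representatives. For $f$ defined on $\R^n$ we set
\[
\Delta f:=f(x)-f(y),\qquad \dd\mu:=\frac{\dd x\dd y}{|x-y|^{n+\theta}},\qquad e_f(x):=\int_{\R^n}\frac{|f(x)-f(y)|^p}{|x-y|^{n+\theta}}\dd y .
\]
Then $\E(\cdot,U)^{1/p}$ is a seminorm and $\int_Ue_f\le\E(f,U)\le2\int_Ue_f$. We shall use the scale invariant quantities
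\[
E(u;x_0,r):=r^{\theta-n}\int_{Q_r(x_0)}e_u\dd x,\qquad
T(u;x_0,r):=\inf_{b\in\R^N}r^\theta\int_{\R^n}\frac{|u-b|^p\dd x}{(r+|x-x_0|)^{n+\theta}},
\]
and the weighted norm $\|f\|_*^p:=\int_{\R^n}|f|^p(1+|x|)^{-n-\theta}\dd x$.

\subsection{Main assumptions}
The set $\Omega\subseteq\R^n$, $n\ge1$, is open, and
\begin{gather}
0<s<1<p<\infty,\qquad sp<n,\label{as}\\
\m\subset\R^N\ \text{is a smooth compact submanifold without boundary.}\label{am}
\end{gather}
We do not require $\m$ to be connected. The nearest point projection $\Pi$ onto $\m$ is smooth and Lipschitz on a compact tubular neighborhood of $\m$. For $b\in\m$, $P(b)$ is the orthogonal projection onto $T_b\m$.

\begin{definition}
A map $u\colon\R^n\to\m$ with $e_u\in L^1_{loc}(\Omega)$ is a minimizer in $\Omega$ if $\E(u,U)\le\E(w,U)$ for every open $U\Subset\Omega$ and every $w\colon\R^n\to\m$ with $w=u$ outside $U$.
\end{definition}

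The proof of Theorem \ref{t2} (iii) needs a slightly larger class.

\begin{definition}
A map $u\colon\R^n\to\m$ with $e_u\in L^1_{loc}(\Omega)$ is a critical point in $\Omega$ if
\begin{align}
\iint|\Delta u|^{p-2}\Delta u\cdot\Delta\big(P(u)\varphi\big)\dd\mu&=0\quad\text{for all }\varphi\in C^\infty_c(\Omega,\R^N),\label{el}\\
\iint|\Delta u|^p\,k_X\dd\mu&=0\quad\text{for all }X\in C^\infty_c(\Omega,\R^n),\label{st}
\end{align}
where
\[
k_X(x,y):=\operatorname{div}X(x)+\operatorname{div}X(y)-(n+\theta)\frac{(x-y)\cdot\Delta X}{|x-y|^2}.
\]
Given $\Lambda\ge0$, a critical point is a $\Lambda$-minimizer if $\E(u,Q)\le\E(w,Q)+\Lambda r^n$ whenever $Q=Q_r(x_0)\Subset\Omega$ and $w\colon\R^n\to\m$ equals $u$ outside $Q$.
\end{definition}

Minimizers are $0$-minimizers. Indeed, \eqref{el} follows by differentiating the energy of $w_\tau=\Pi(u+\tau\varphi)$ at $\tau=0$, which is allowed since $|\Delta(w_\tau-u)|\le c(\varphi)|\tau|(|\Delta u|+|\Delta\varphi|)$. Likewise, \eqref{st} follows by changing variables in the energy of $u\circ({\rm id}+\tau X)^{-1}$ and differentiating.

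If $u$ is a $\Lambda$-minimizer, then $u(x_0+r\,\cdot)$ is a $\Lambda r^\theta$-minimizer in the rescaled domain. We define
\[
\Sigma(u):=\Big\{x\in\Omega\colon\liminf_{r\to0}E(u;x,r)>0\Big\}.
\]
Finally, for every $u\colon\R^n\to\m$ there is $b\in\m$ with
\begin{equation}\label{poi}
\|u-b\|_*^p\le cT(u;0,1)\le cE(u;0,1).
\end{equation}
For the first inequality, replace $b'\in\R^N$ by a nearest point $b\in\m$ and note that $|u-b|\le2|u-b'|$. For the second, note that $\|u-u(x)\|_*^p\le ce_u(x)$ for $x\in Q_1$.

\subsection{Well-known results}
We start with Schoenberg's embedding \cite{Sb}.

\begin{lemma}\label{sch}
If $0<p\le2$, there are a separable real Hilbert space $\mathbb H$ and a map $J\colon\R^N\to\mathbb H$ such that $|J(a)-J(b)|^2=|a-b|^p$ for all $a,b\in\R^N$.
\end{lemma}
\begin{proof}
For $p=2$ take the identity. For $p<2$ take $\mathbb H=L^2(\R^N,\mathbb C)$ and $J(a)(\xi)=c(e^{ia\cdot\xi}-1)|\xi|^{-(N+p)/2}$. The integral giving $|J(a)-J(b)|^2$ converges and, as a function of $a-b$, is radial and $p$-homogeneous.
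\end{proof}

Let $0<\theta<2$. The extension of a bounded map $w\colon\R^n\to\mathbb H$ is
\begin{equation}\label{ext}
W(x,t):=\int_{\R^n}K_t(x-y)w(y)\dd y,\qquad K_t(x):=\frac{c(n,\theta)\,t^\theta}{(|x|^2+t^2)^{(n+\theta)/2}},\qquad t>0,
\end{equation}
with $\int K_t=1$. Set $\mathcal D(V,A):=\int_At^{1-\theta}|\nabla V|^2\dd x\dd t$, and let $\mathbb B_r^+(x_0)\subset\R^{n+1}_+$ be the half ball of radius $r$ centered at $(x_0,0)$. By \cite{CS}, if also $w\in W^{\theta/2,2}(\R^n,\mathbb H)$, then
\begin{equation}\label{cs}
d_{n,\theta}\iint|\Delta w|^2\dd\mu=\mathcal D(W,\R^{n+1}_+)\le\mathcal D(V,\R^{n+1}_+)
\end{equation}
for every $V$ with trace $w$, where $d_{n,\theta}>0$. For all bounded $w$ we have the local trace inequality
\begin{equation}\label{tr}
\iint_{B_r(x_0)\times B_r(x_0)}|\Delta w|^2\dd\mu\le c\,\mathcal D(W,\mathbb B^+_{3r}(x_0)),
\end{equation}
see \cite[Section 2]{MPS}. It follows from Hardy's inequality on joining $(x,0)$ to $(y,0)$ by two vertical segments and a horizontal one at height $|x-y|$. Both facts are usually stated for real functions, and pass to $\mathbb H$ by summing over an orthonormal basis.

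We also need two density theorems. If $g\in L^1_{loc}(\Omega)$ and $0<\theta<n$, then by \cite[Section 2.4.3]{EG}
\begin{equation}\label{den1}
\lim_{r\to0}r^{\theta-n}\int_{Q_r(x)}|g|\dd y=0\quad\text{for }\Ha^{n-\theta}\text{-a.e. }x\in\Omega.
\end{equation}
If $A\subset\R^n$, $d\ge0$ and $\Ha^d_\infty$ is the Hausdorff content, then by \cite[2.10.19]{Fe}
\begin{equation}\label{den2}
\limsup_{r\to0}r^{-d}\,\Ha^d_\infty(A\cap\bar B_r(x))>0\quad\text{for }\Ha^d\text{-a.e. }x\in A.
\end{equation}

\subsection{Comparison maps}
The next lemma shows that $e_f$ behaves under changes of variable much as $|Df|^p$ does. Estimate \eqref{haj} is a pointwise inequality of Haj\l asz type.

\begin{lemma}\label{chain}
Let $f\colon\R^n\to\R^N$ be Borel. For all $x\neq y$,
\begin{equation}\label{haj}
|f(x)-f(y)|^p\le c|x-y|^\theta\big(e_f(x)+e_f(y)\big).
\end{equation}
If $\Psi\colon A\to\R^n$ and $\lambda\colon A\to(0,\infty)$ are Borel and $|\Psi(x)-\Psi(y)|\le\lambda(x)|x-y|$ for all $x,y\in A\subset\R^n$, then
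\begin{equation}\label{ch}
\iint_{A\times A}|\Delta(f\circ\Psi)|^p\dd\mu\le c\int_A\lambda^\theta\,e_f\circ\Psi\dd x .
\end{equation}
\end{lemma}
\begin{proof}
Let $G(x,r):=\int_{B_r(x)}|f(x)-f(z)|^p|x-z|^{-n}\dd z$. We average the triangle inequality through $z$ over the ball with diameter $[x,y]$ and get
\[
|f(x)-f(y)|^p\le cG(x,|x-y|)+cG(y,|x-y|).
\]
Since $G(x,r)\le r^\theta e_f(x)$, this gives \eqref{haj}. As $G$ is nondecreasing in $r$, by symmetry the left-hand side of \eqref{ch} is at most $c\iint_{A\times A}G(\Psi(x),\lambda(x)|x-y|)\dd\mu$. By Fubini's theorem, $\int_{\R^n}G(\xi,\lambda|h|)|h|^{-n-\theta}\dd h=c\lambda^\theta e_f(\xi)$, and \eqref{ch} follows.
\end{proof}

Let $\delta>0$ and let $\varrho/\delta\ge10$ be an integer. To the pair $(\varrho,\delta)$ we associate
\[
L:=\big\{\big||x|_\infty-\varrho\big|<4\delta\big\},\qquad U:=Q_{\varrho+4\delta},
\]
and the function $\eta_0$ which equals $1$ on $Q_\varrho$, vanishes outside $Q_{\varrho+\delta}$ and is affine in $|x|_\infty$ in between. Integrating the $p$-th power of
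\[
|\Delta((1-\eta_0)f)|\le(1-\eta_0(x))|\Delta f|+|f(y)||\Delta\eta_0|
\]
over $U\times\R^n$ gives
\begin{equation}\label{cut}
\E((1-\eta_0)f,U)\le c\int_Le_f\dd x+c(\varrho,\delta)\|f\|_*^p .
\end{equation}
The following lemma of Luckhaus type turns a linear interpolation into an admissible competitor.

\begin{lemma}\label{glue}
There is $\varepsilon_*\equiv\varepsilon_*(\texttt{data})>0$ with the following property. Let $u,v\colon\R^n\to\m$, and set $\bar u:=u+\eta_0(v-u)$,
\[
I_0:=\delta^{-\theta}\int_L|u-v|^p\dd x,\qquad I:=I_0+\int_L(e_u+e_v)\dd x .
\]
If $I<\infty$ and $I_0^{1/n}I^{1-1/n}\le\varepsilon_*\delta^{n-\theta}$, there is $w\colon\R^n\to\m$ such that $w=\bar u$ outside $L$ and $\E(w-\bar u,\R^n)\le cI$.
\end{lemma}
\begin{proof}
By scaling we take $\delta=1$. We put $L_j:=\{||x|_\infty-\varrho|<j\}$, $f:=v-u$ and $g:=e_u+e_v+|f|^p$. Thus $L=L_4$, $e_f\le cg$ and $\int_Lg=I$.

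\subsubsection*{Step 1: A singular retraction}
Divide $\partial Q_\varrho$ into unit $(n-1)$-cubes with integer vertices. Let $S$ be the union of their $(\ell-1)$-dimensional faces, with $S=\emptyset$ if $\ell=0$. The cones over these cubes divide the shell $\mathcal A:=\{\varrho\le|x|_\infty\le\varrho+1\}$ into cells. Each cell has uniformly bi-Lipschitz coordinates $\xi\in[-1,1]^n$, where $\xi_1,\dots,\xi_{n-1}$ are affine coordinates of $\varrho x/|x|_\infty$ in its cube and $\xi_n=2(|x|_\infty-\varrho)-1$.

Let $m(\xi)$ be the maximum of $|\xi_n|$ and the $\ell$-th smallest of $|\xi_1|,\dots,|\xi_{n-1}|$. Note that $\ell\le n-1$; for $\ell=0$ we put $m=|\xi_n|$. Where $m>0$, define
\[
\mathcal R(\xi)_i:=\max\big\{-1,\min\{1,\xi_i/m(\xi)\}\big\},\qquad i=1,\dots,n.
\]
The map $\mathcal R$ preserves each face of the cell. The formulas are invariant under permutations and sign changes of $\xi_1,\dots,\xi_{n-1}$, so they agree on faces shared by two cells. On $\partial\mathcal A$ we have $m=1$ and $\mathcal R={\rm id}$, and we extend both in this way to $\R^n$. We discard the null set $\{m=0\}$.

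The function $m$ is $c$-Lipschitz, $|\mathcal R-{\rm id}|\le c$, and $\mathcal R$ is locally Lipschitz on $\{m>0\}$ with $|D\mathcal R|\le c/m$. Consequently
\begin{equation}\label{rl}
|\mathcal R(x)-\mathcal R(y)|\le c\,\frac{|x-y|}{m(x)} .
\end{equation}
Indeed, if $|x-y|\le m(x)/c$, then $m\ge m(x)/2$ on the segment $[x,y]$; otherwise we use $|\mathcal R-{\rm id}|\le c$. In each cell $|\{m<t\}|\le ct^{\ell+1}$. Since $\theta<\ell+1$,
\begin{equation}\label{mi}
\int_{B_1(z)}m^{-\theta}\dd x\le c\quad\text{for all }z\in\R^n .
\end{equation}
Let $\mathcal C$ be the Lipschitz radial map that collapses $\mathcal A$ onto $\partial Q_\varrho$, stretches $\{\varrho+1\le|x|_\infty\le\varrho+2\}$ affinely along rays onto $\{\varrho\le|x|_\infty\le\varrho+2\}$, and is the identity elsewhere. Set $\eta:=\eta_0\circ\mathcal R$. If $0<\eta(x)<1$, then $x\in\mathcal A$ and $|\xi_n|<m$. In that case all but at most $\ell-1$ of the first $n-1$ coordinates of $\mathcal R(\xi)$ equal $\pm1$. Hence
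\begin{equation}\label{sk}
0<\eta(x)<1\quad\Longrightarrow\quad x\in\mathcal A\ \text{ and }\ \mathcal C(\mathcal R(x))\in S .
\end{equation}

\subsubsection*{Step 2: Generic position}
Let $\zeta$ be a $1$-Lipschitz cut-off function, equal to $1$ on $L_2$ and to $0$ outside $L_3$. For $a\in B_{1/2}$ set $\Psi_a:=\mathcal C\circ\mathcal R+\zeta a$. This map sends $L$ into $L$ and is the identity outside $L_3$. On $L\setminus L_2$ we have $m=1$ and $\Psi_a$ is uniformly bi-Lipschitz. For $x\in L_2$,
\[
\int_{B_{1/2}}g(\Psi_a(x))\dd a\le\int_{L\cap B_c(x)}g\dd z .
\]
We use Fubini's theorem together with \eqref{mi} and, if $\ell\ge1$, with $\Ha^{\ell-1}(S\cap B_1(z))\le c$. This yields $a\in B_{1/2}$ such that $\Psi:=\Psi_a$ satisfies
\begin{equation}\label{gen}
\int_Lm^{-\theta}g\circ\Psi\dd x\le cI,\qquad\int_{S+a}g\dd\Ha^{\ell-1}\le cI,\qquad\int_{S+a}|f|^p\dd\Ha^{\ell-1}\le cI_0 .
\end{equation}

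\subsubsection*{Step 3: Distance from the manifold}
Set $\tilde w:=u\circ\Psi+\eta\,f\circ\Psi$. It belongs to $\m$ wherever $\eta\in\{0,1\}$. At almost every other point $x$ we have $\ell\ge1$ and, by \eqref{sk} and \eqref{gen}, $z:=\Psi(x)$ lies in $S+a$ and $g(z)<\infty$. Put $j:=\ell-1$. By \eqref{gen}, for each $i\ge0$ there is $z_i\in(S+a)\cap B_{2^{-i}}(z)$ with
\[
g(z_i)\le c2^{ij}I,\qquad|f(z_i)|^p\le c2^{ij}I_0 .
\]
Since $j\le\theta-1$, \eqref{haj} shows that $f(z_i)\to f(z)$ and $|f(z_i)-f(z_{i+1})|^p\le c2^{-i(\theta-j)}I$. Summing,
\[
|f(z)|^p\le c\inf_{i\ge0}\big(2^{ij}I_0+2^{-i(\theta-j)}I\big)\le cI_0^{1-j/\theta}I^{j/\theta}\le cI_0^{1/n}I^{1-1/n}\le c\varepsilon_*,
\]
where we used $I_0\le I$ and $1-j/\theta\ge1/n$. For small $\varepsilon_*$ the map $w:=\Pi(\tilde w)$ is therefore defined almost everywhere. It equals $\bar u$ outside $L_3$.

\subsubsection*{Step 4: Energy estimate}
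Since $w-\bar u$ vanishes outside $L_3$,
\[
\E(w-\bar u,\R^n)\le c\iint_{L\times L}\big(|\Delta w|^p+|\Delta\bar u|^p\big)\dd\mu+c\int_{L}|w-\bar u|^p\dd x .
\]
We have $|\Delta w|\le c\big(|\Delta(u\circ\Psi)|+|\Delta(f\circ\Psi)|+|f(\Psi(x))||\Delta\eta|\big)$. By \eqref{rl}, we may apply \eqref{ch} with $\lambda=c/m$, and $|\Delta\eta|\le\min\{1,c|x-y|/m(x)\}$ gives $e_\eta\le cm^{-\theta}$. So the term with $\Delta w$ is at most $cI$ by \eqref{gen}. The term with $\Delta\bar u$ is estimated in the same way, with ${\rm id}$ and $\eta_0$ in place of $\Psi$ and $\eta$. Finally, $u=\Pi(u)$, $|\Psi-{\rm id}|\le c$ and \eqref{haj} give
\[
|w-\bar u|^p\le c\big(|u\circ\Psi-u|^p+|f\circ\Psi|^p+|f|^p\big)\le c(g\circ\Psi+g),
\]
whose integral over $L$ is at most $cI$.
\end{proof}

\section{Partial regularity}\label{partial}
In this section $p>1$ is arbitrary.

\subsection{Basic regularity results}
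Lemma \ref{glue} gives at once an inequality of Caccioppoli type.

\begin{lemma}\label{cacc}
There is $\varepsilon_c\equiv\varepsilon_c(\texttt{data})>0$ such that, if $u$ is a $\Lambda$-minimizer in $\Omega$, $Q_r(x_0)\Subset\Omega$ and $E(u;x_0,r)\le\varepsilon_c$, then
\[
E(u;x_0,r/2)\le\tfrac14E(u;x_0,r)+cT(u;x_0,r)+c\Lambda r^\theta .
\]
\end{lemma}
\begin{proof}
Let $x_0=0$, $r=1$, and write $E,T$ for the two quantities at this scale. Take $b\in\m$ as in \eqref{poi}. For small $\delta$, the set $Q_1\setminus Q_{1/2}$ contains at least $1/(c\delta)$ disjoint layers $L$ with $\varrho\in\delta\mathbb N$. We choose one with $\int_Le_u\le c\delta E$. For $v\equiv b$ we then have
\[
I\le c\delta E+c\delta^{-\theta}T\le c\delta^{-\theta}\varepsilon_c .
\]
If $\varepsilon_c$ is small in terms of $\delta$, Lemma \ref{glue} provides a competitor $w$ in $U$. Since $\bar u-b=(1-\eta_0)(u-b)$, \eqref{cut} yields
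\[
\int_{Q_{1/2}}e_u\dd x\le\E(w,U)+\Lambda\le c\,\E(\bar u,U)+cI+\Lambda\le c\delta E+c(\delta)T+\Lambda .
\]
We fix first $\delta$ and then $\varepsilon_c$.
\end{proof}

We turn to the unconstrained system. For $R\ge2$, we say that $f\in W^{s,p}(B_R,\R^N)$ solves $(P_R)$ with right-hand side $g$ if
\[
\iint_{B_R\times B_R}|\Delta f|^{p-2}\Delta f\cdot\Delta\varphi\dd\mu=\int_{B_1}g\cdot\varphi\dd x
\]
for all $\varphi\in W^{s,p}(B_R,\R^N)$ vanishing outside $B_1$. H\"older continuity for the scalar equation is proved in \cite{DKP}, and local boundedness for the system in \cite{BDNS}. We need a H\"older estimate for the system. As in Caffarelli's argument for local systems \cite{Ca}, we show that the image of $f$ lies in smaller and smaller balls.

\begin{lemma}\label{hol}
Let $A\ge1$ and let $f$ solve $(P_2)$, with $\int_{B_2}|f|^p\le A$ and $|g|\le A(1+|f|^{p-1})$. There are $\alpha\in(0,s)$ and $c$, depending on $\texttt{data}$ and $A$, and $b\in\R^N$ with $|b|\le c$, such that $|f(x)-b|\le c|x|^\alpha$ for a.e. $x\in B_{1/4}$.
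\end{lemma}
\begin{proof}
For a scalar function $\phi\ge0$ we have the identity
\[
2\Delta f\cdot\Delta(\phi f)=(\phi(x)+\phi(y))|\Delta f|^2+\Delta\phi\,\Delta(|f|^2).
\]
We label each pair of points so that $|f(x)|\ge|f(y)|$, and deduce
\begin{equation}\label{alg}
\begin{split}
&|\Delta f|^{p-2}\Delta f\cdot\Delta(\phi f)\ge\tfrac12(\phi(x)+\phi(y))|\Delta f|^p-\mathcal L,\\
&\mathcal L:=|\Delta f|^{p-2}|f(x)|\big(|f(x)|-|f(y)|\big)\big(\phi(y)-\phi(x)\big)_+ .
\end{split}
\end{equation}
All constants in the first two steps are independent of $R$.

\subsubsection*{Step 1: A De Giorgi lemma}
Let $f$ solve $(P_R)$ with $|g|\le A(1+|f|^{p-1})$ and $\int_{B_R}|f|^p(1+|x|)^{-n-\theta}\dd x\le A$. We claim that, for $k\in[0,1]$ and $h\in(0,1]$,
\begin{equation}\label{dg}
\int_{B_{1/2}}(|f|-k)_+^p\dd x\le\frac{h^{p(1+n/\theta)}}{c(A)}\quad\Longrightarrow\quad|f|\le k+h\ \text{ in }B_{1/4}.
\end{equation}
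Set $r_i:=(1+2^{-i})/4$, $k_i:=k+h(1-2^{-i})$ and $Y_i:=\int_{B_{r_i}}(|f|-k_i)_+^p$. Let $\eta$ be a $c2^i$-Lipschitz cut-off function, equal to $1$ on $B_{r_{i+1}}$ and supported in $B_{(r_i+r_{i+1})/2}$. Let $\chi$ be a nondecreasing Lipschitz function of $|f|$, equal to $0$ for $|f|\le(k_i+k_{i+1})/2$ and to $1$ for $|f|\ge k_{i+1}$. Then
\[
Z_i:=\int_{B_{r_i}}\chi\,(1+|f|^p)\dd x\le c(2^i/h)^pY_i .
\]
Take $\phi=\eta^p\chi$. As $\chi(x)\ge\chi(y)$, we have $\phi(y)-\phi(x)\le p\chi(y)\eta(y)^{p-1}|\Delta\eta|$. Young's inequality gives
\[
\mathcal L\le\tfrac14\phi(y)|\Delta f|^p+c\min\{\chi(x),\chi(y)\}\big(|f(x)|^p+|f(y)|^p\big)|\Delta\eta|^p .
\]
The $\mu$-integral of the last term over $B_{r_i}\times B_{r_i}$ is at most $c2^{ip}Z_i$. In the other pairs that contribute, one point lies in the support of $\eta$ and the other, say $z$, lies outside $B_{r_i}$. The kernel is then at most $c2^{i(n+\theta)}(1+|z|)^{-n-\theta}$, so these pairs contribute at most $c(A)2^{i(n+\theta)}Z_i$. Moreover $\int|g||f|\phi\le2AZ_i$. Testing with $\phi f$, we obtain
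\[
\iint_{B_R\times B_R}(\phi(x)+\phi(y))|\Delta f|^p\dd\mu\le c(A)2^{i(n+p)}Z_i .
\]
The left-hand side bounds the $p$-th power of the $W^{s,p}(B_{r_{i+1}})$-seminorm of $(|f|-k_{i+1})_+$. The embedding of $W^{s,p}$ in $L^{np/(n-\theta)}$ and H\"older's inequality now give
\[
Y_{i+1}\le c(A)2^{i(n+p)}Z_i^{1+\theta/n}\le c(A)\,2^{i(n+3p)}h^{-p(1+\theta/n)}Y_i^{1+\theta/n}.
\]
Under the assumption in \eqref{dg} this forces $Y_i\to0$, see \cite[Lemma 7.1]{Gi}.

\subsubsection*{Step 2: Shrinking the image}
We claim that there are $\delta>0$ and $\lambda\in(1/2,1)$, depending only on $\texttt{data}$, with the following property. If $f$ solves $(P_R)$ with $|f|\le1$ in $B_R$ and $|g|\le\delta$, then $|f-b|\le\lambda$ in $B_{1/4}$ for some $b\in\R^N$.

By \eqref{dg} applied to $f-b$, there is $c_0>0$ such that $|b|\le1$ and $\int_{B_{1/2}}|f-b|^p\le c_0$ imply $|f-b|\le1/2$ in $B_{1/4}$. So we may assume that no such $b$ exists. Taking $b=f(x)$ we find
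\begin{equation}\label{low}
\int_{B_R}\frac{|f(x)-f(y)|^p}{|x-y|^{n+\theta}}\dd y\ge2^{-n-\theta}c_0\quad\text{for a.e. }x\in B_1 .
\end{equation}
Let $q:=\max\{1,p/2\}<p$ and fix $M>q$ with $M(p/q-1)>p(1+n/\theta)$. Let $\zeta$ be a Lipschitz cut-off function between $B_{1/2}$ and $B_1$. For $h\in(0,1)$ set
\[
\psi:=(|f|-1+h\zeta)_+,\qquad\phi:=\psi^M,\qquad t:=h|\Delta\zeta| .
\]
If $\mathcal L\ne0$, then $\psi(y)>\psi(x)$, and both $\psi(y)-\psi(x)$ and $|f(x)|-|f(y)|$ are at most $t$. Hence
\[
\mathcal L\le M\psi(y)^{M-1}|\Delta f|^{p-2}\min\{|\Delta f|,t\}\,t\le\tfrac14\psi(y)^M|\Delta f|^p+c\,\psi(y)^{M-q}t^p .
\]
For $p\le2$ the last step uses $|\Delta f|^{p-2}\min\{|\Delta f|,t\}\le t^{p-1}$. For $p>2$ it is Young's inequality with exponents $p/(p-2)$ and $p/2$. We test with $\phi f$, which vanishes outside $B_1$, and use \eqref{alg} and \eqref{low}:
\[
\int_{B_1}\psi^M\dd x\le ch^p\int_{B_1}\psi^{M-q}\dd x+c\delta\int_{B_1}\psi^M\dd x .
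\]
For small $\delta$ the last term is absorbed, and H\"older's inequality gives $\int\psi^M\le ch^{Mp/q}$. Therefore
\[
\int_{B_{1/2}}(|f|-1+h/2)_+^p\dd x\le|\{\psi>h/2\}|\le ch^{M(p/q-1)} .
\]
By the choice of $M$, for small $h$ we can apply \eqref{dg} with level $1-h/2$ and gap $h/4$. The claim follows with $\lambda=1-h/4$.

\subsubsection*{Step 3: Iteration}
Let $f$ be as in the statement. Applying \eqref{dg} to $f/c_1$, with $c_1\equiv c_1(A)$ large, we get $|f|\le c_1$ in $B_{1/4}$. Let $R\ge2$ and $\varrho_i:=(4R)^{-i}/4$. We construct $b_i\in\R^N$, starting with $b_0=0$, such that
\begin{equation}\label{ind}
|f-b_i|\le c_1\lambda^i\quad\text{in }B_{\varrho_i}.
\end{equation}
Suppose this holds up to the index $i$. The map $(f(\varrho_i\,\cdot/R)-b_i)/(c_1\lambda^i)$ solves $(P_R)$, with a right-hand side $g_i$ that includes the interaction with $B_2\setminus B_{\varrho_i}$. We split this set into $B_2\setminus B_{\varrho_0}$ and the annuli $B_{\varrho_{j-1}}\setminus B_{\varrho_j}$, and get
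\[
|g_i|\le c(A)\lambda^{i(1-p)}\Big(\frac{\varrho_i}{R}\Big)^\theta\sum_{j=0}^i\lambda^{j(p-1)}\varrho_j^{-\theta}
=c(A)R^{-\theta}\sum_{j=0}^i\big(\lambda^{1-p}(4R)^{-\theta}\big)^{i-j}.
\]
For $R$ large, independently of $i$, this is at most $\delta$. Step 2 then gives $b_{i+1}$. By \eqref{ind} the $b_i$ converge geometrically to some $b$, and the lemma follows for any $\alpha\in(0,s)$ with $(4R)^{-\alpha}\ge\lambda$.
\end{proof}

\begin{lemma}\label{dec}
There are $\gamma\in(0,1]$ and $c_*$, depending on $\texttt{data}$, and for each $k\in\mathbb N$ a number $\varepsilon_k>0$, with the following property. If $u$ satisfies \eqref{el}, $Q_r(x_0)\Subset\Omega$ and $E(u;x_0,r)\le\varepsilon_k$, then
\[
T(u;x_0,2^{-i}r)\le c_*2^{-i\gamma}E(u;x_0,r)\quad\text{for }i=0,\dots,k .
\]
\end{lemma}
\begin{proof}
Let $x_0=0$ and $r=1$. If $E=0$ the map is constant. Consider then any sequence $u_j$ satisfying \eqref{el} in $Q_1$, with $0<\sigma_j^p:=E(u_j;0,1)\to0$. Take $b_j\in\m$ as in \eqref{poi} and set $f_j:=(u_j-b_j)/\sigma_j$. Then $\int_{Q_1}e_{f_j}=1$ and $\|f_j\|_*\le c$. Along a subsequence, $b_j\to b_\infty$ and $f_j\to f\in W^{s,p}(B_1,\R^N)$ in $L^p(B_1)$ and almost everywhere. Since $|f_j-P(b_j)f_j|\le c\sigma_j|f_j|^2$, we have $P(b_\infty)f=f$.

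Let $\varphi\in C_c^\infty(B_{3/4},\R^N)$. We have $\E((P(u_j)-P(b_j))\varphi,\R^n)\le c(\varphi)\sigma_j^p$. So \eqref{el} and H\"older's inequality give
\[
\iint_{B_1\times B_1}|\Delta f_j|^{p-2}\Delta f_j\cdot P(b_j)\Delta\varphi\dd\mu+\int_{B_{3/4}}g_j\cdot P(b_j)\varphi\dd x\to0,
\]
where
\[
g_j(x):=2\int_{\R^n\setminus B_1}\frac{|\Delta f_j|^{p-2}\Delta f_j}{|x-y|^{n+\theta}}\dd y,\qquad|g_j|\le c(1+|f_j|^{p-1})\ \text{ in }B_{3/4}.
\]
Along a further subsequence, $g_j\rightharpoonup g$ in $L^{p'}(B_{3/4})$, with $|g|\le c(1+|f|^{p-1})$. The functions $|\Delta f_j|^{p-2}\Delta f_j$ are bounded in $L^{p'}(B_1\times B_1,\mu)$ and converge almost everywhere, hence weakly. We pass to the limit and use $P(b_\infty)f=f$. By density, $f(\cdot/2)$ satisfies the assumptions of Lemma \ref{hol} with $A\equiv A(\texttt{data})$. Hence $|f-b|\le c|x|^\alpha$ in $B_{1/8}$, with $|b|\le c$. Since $\alpha p<\theta$, for each $\varrho\in(0,1]$ we get
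\[
\limsup_{j\to\infty}\frac{T(u_j;0,\varrho)}{\sigma_j^p}\le c\varrho^\theta\int_{B_{1/8}}\frac{|x|^{\alpha p}\dd x}{(\varrho+|x|)^{n+\theta}}+c\varrho^\theta\le c_2\varrho^{\alpha p},
\]
where $c_2\equiv c_2(\texttt{data})$. For fixed $k$ only finitely many radii are involved. The lemma follows by contradiction, with $c_*=2c_2$ and $\gamma=\min\{1,\alpha p\}$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
The theorem is a consequence of the following criterion.

\begin{proposition}\label{eps}
There are $\varepsilon,\beta\in(0,1)$, depending on $\texttt{data}$, with the following property. If $u$ is a $\Lambda$-minimizer in $\Omega$, $Q_r(x_0)\Subset\Omega$ and
\[
E(u;x_0,r)+\Lambda r^\theta<\varepsilon,
\]
then $Q_{r/2}(x_0)\cap\Sigma(u)=\emptyset$ and $u\in C^{0,\beta}_{loc}(Q_{r/2}(x_0),\m)$.
\end{proposition}
\begin{proof}
Let $Q_\varrho(y)\Subset\Omega$, $k\in\mathbb N$ and $E(u;y,\varrho)\le\min\{\varepsilon_k,2^{-kn}\varepsilon_c\}$. Then Lemma \ref{cacc} applies at the radii $2^{-i}\varrho$, $0\le i<k$. Combining it with Lemma \ref{dec} we get
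\[
E(u;y,2^{-k}\varrho)\le\Big(4^{-k}+c\sum_{i=0}^{k-1}4^{i-k}2^{-i\gamma}\Big)E(u;y,\varrho)+c\Lambda\varrho^\theta .
\]
The bracket is at most $c2^{-k\gamma}$. We fix $k$ so that it is at most $1/2$, and put $\tau:=2^{-k}$. Thus
\[
E(u;y,\tau\varrho)\le\tfrac12E(u;y,\varrho)+c\Lambda\varrho^\theta .
\]
For $y\in Q_{r/2}(x_0)$ we have $E(u;y,r/2)\le2^n\varepsilon$. If $\varepsilon$ is small, the last inequality preserves the smallness condition and can be iterated. We obtain $\beta\in(0,1)$ such that $E(u;y,\varrho)\le c(\varrho/r)^{p\beta}$ for all $\varrho\le r/2$. In particular $y\notin\Sigma(u)$. The $p$-th power of the $L^p$ mean oscillation of $u$ on $Q_\varrho(y)$ is at most $cE(u;y,\varrho)$, so Campanato's theorem concludes the proof.
\end{proof}

By Proposition \ref{eps}, $\Sigma(u)$ is relatively closed and $u$ is locally $\beta$-H\"older continuous in its complement. By \eqref{den1} with $g=e_u$, we have $\Ha^{n-\theta}(\Sigma(u))=0$. This proves Theorem \ref{t1}, and in fact proves it for all $\Lambda$-minimizers.

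\section{The optimal size of the singular set}\label{sing}
The blow-up analysis rests on a compactness lemma, valid for all $p>1$, and on the monotonicity formula.

\begin{lemma}\label{comp}
Let $u_j$ be $\Lambda_j$-minimizers in $Q_{R_j}$, where $\Lambda_j\to0$ and $R_j\to\infty$. Assume that $\limsup_j\E(u_j,Q_R)<\infty$ for every $R$. Then a subsequence converges almost everywhere to a minimizer $u$ in $\R^n$, and $e_{u_j}\to e_u$ in $L^1_{loc}(\R^n)$. If $x_j\in\Sigma(u_j)$ and $x_j\to x_0$ along this subsequence, then $x_0\in\Sigma(u)$.
\end{lemma}
\begin{proof}
By the compact embedding of $W^{s,p}$ in $L^p$ on cubes, we may assume that $u_j\to u$ almost everywhere. Then $u$ takes values in $\m$, $\|u_j-u\|_*\to0$, and $e_u\in L^1_{loc}(\R^n)$ by Fatou's lemma.

\subsubsection*{Step 1: Minimality and convergence of the energies}
Let $v\colon\R^n\to\m$ satisfy $v=u$ outside $Q_R$ and $\E(v,Q_R)<\infty$. Then $e_v\in L^1_{loc}(\R^n)$. Fix a small $\delta$. In what follows $C$ is independent of $j$ and $\delta$. For each large $j$ there is $\varrho\in\delta\mathbb N$ whose layer $L$ lies in $Q_{R+2}\setminus Q_{R+1}$ and satisfies
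\[
\int_L(e_{u_j}+e_u+e_v)\dd x\le C\delta .
\]
Only finitely many values of $\varrho$ occur. We split the sequence accordingly and treat $\varrho$ as fixed.

As $v=u$ on $L$, for the pair $(u_j,v)$ we have $I_0\to0$ and $I\le C\delta+o(1)$. So for large $j$ Lemma \ref{glue} provides a competitor $w_j$ for $u_j$ in $U$. The corresponding linear interpolation is $v+(1-\eta_0)(u_j-u)$. By the triangle inequality and \eqref{cut},
\[
\limsup_{j\to\infty}\E(u_j,U)\le\limsup_{j\to\infty}\E(w_j,U)\le\E(v,U)+C\delta^{1/p}.
\]
On pairs with no point in $Q_R$ we have $\Delta v=\Delta u$, so Fatou's lemma allows us to remove these pairs from both sides. Letting $\delta\to0$, we arrive at
\[
\E(u,Q_R)\le\liminf_{j\to\infty}\E(u_j,Q_R)\le\limsup_{j\to\infty}\E(u_j,Q_R)\le\E(v,Q_R).
\]
Hence $u$ is a minimizer. The choice $v=u$ shows that the energies converge. By Scheff\'e's lemma, $|\Delta u_j|^p\to|\Delta u|^p$ in $L^1(Q_R\times\R^n,\mu)$, and so $e_{u_j}\to e_u$ in $L^1(Q_R)$.

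\subsubsection*{Step 2: Singular points}
If $x_0\notin\Sigma(u)$, then $E(u;x_0,r)<\varepsilon$ for some $r$. For large $j$ we get $E(u_j;x_0,r)+\Lambda_jr^\theta<\varepsilon$. By Proposition \ref{eps}, $\Sigma(u_j)$ does not meet $Q_{r/2}(x_0)$.
\end{proof}

For the rest of this section $p\le2$, so that $\theta<2$. Given $u\colon\R^n\to\m$, let $W_u$ be the extension \eqref{ext} of $J\circ u$, with $J$ as in Lemma \ref{sch}. We define
\[
\Theta(u;x_0,r):=r^{\theta-n}\,\mathcal D(W_u,\mathbb B_r^+(x_0)).
\]
This density does not depend on the choice of $J$. Indeed, $\int\nabla K_t\dd x=0$ gives
\[
|\nabla W_u(x,t)|^2=-\frac12\iint\nabla K_t(x-y)\cdot\nabla K_t(x-z)\,|u(y)-u(z)|^p\dd y\dd z,
\]
where $\nabla$ is the gradient in $(x,t)$.

\begin{lemma}[Monotonicity formula]\label{mono}
Let $p\le2$, and let $u\colon\R^n\to\m$ satisfy $e_u\in L^1_{loc}(\Omega)$ and \eqref{st}. If $B_R(x_0)\Subset\Omega$ and $0<r<R$, then $\Theta(u;x_0,R)<\infty$ and
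\begin{equation}\label{mf}
\Theta(u;x_0,R)-\Theta(u;x_0,r)=2\int_{\mathbb B_R^+(x_0)\setminus\mathbb B_r^+(x_0)}t^{1-\theta}\,\frac{|Z\cdot\nabla W_u|^2}{|Z|^{n+2-\theta}}\dd x\dd t,
\end{equation}
where $Z:=(x-x_0,t)$. Moreover, $\limsup_{r\to0}E(u;x_0,r)<\infty$.
\end{lemma}
\begin{proof}
Let $Y$ be a smooth vector field on $\R^{n+1}$, compactly supported in $\{|Z|<R\}$, whose last component $Y_{n+1}$ vanishes on $\{t=0\}$. Let $X$ be its restriction to $\R^n\times\{0\}$. We claim that
\begin{equation}\label{fv}
\begin{split}
\int_{\R^{n+1}_+}t^{1-\theta}\Big[|\nabla W|^2\Big(\operatorname{div}Y+(1-\theta)\frac{Y_{n+1}}t\Big)&-2\sum_{i,k}\langle\partial_iW,\partial_kW\rangle\,\partial_iY_k\Big]\dd x\dd t\\
&=d_{n,\theta}\iint|\Delta w|^2k_X\dd\mu
\end{split}
\end{equation}
for $w=J\circ u$ and $W=W_u$.

First let $w$ be any bounded map in $W^{\theta/2,2}(\R^n,\mathbb H)$, with extension $W$. For small $|\tau|$ consider
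\[
\tau\mapsto\mathcal D\big(W\circ({\rm id}+\tau Y)^{-1},\R^{n+1}_+\big)-d_{n,\theta}\iint\big|\Delta\big(w\circ({\rm id}+\tau X)^{-1}\big)\big|^2\dd\mu .
\]
By \eqref{cs} this function is nonnegative and vanishes at $\tau=0$. After a change of variables, both terms can be differentiated under the integral sign, because $Y_{n+1}/t$ is bounded. The vanishing of the derivative at $\tau=0$ is \eqref{fv}.

Now let $w=J\circ u$, so that $|\Delta w|^2=|\Delta u|^p$. Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $\bar B_R(x_0)$. Take also uniformly bounded maps $\tilde w_j\in C_c^\infty(\R^n,\mathbb H)$ converging to $w$ almost everywhere. The maps $w_j:=\zeta w+(1-\zeta)\tilde w_j$ belong to $W^{\theta/2,2}(\R^n,\mathbb H)$, so they satisfy \eqref{fv} together with their extensions $W_j$. For $(x,t)\in\mathbb B_R^+(x_0)$ and $y$ in the support of $1-\zeta$ we have
\[
|\nabla K_t(x-y)|\le Ct^{\theta-1}(1+|y|)^{-n-\theta}.
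\]
Hence $|\nabla(W_j-W_u)|\le o(1)\,t^{\theta-1}$ in $\mathbb B_R^+(x_0)$. It follows that $\mathcal D(W_j-W_u,\mathbb B_R^+(x_0))\to0$, and in particular $\Theta(u;x_0,R)<\infty$. On the right-hand side of \eqref{fv}, $k_X$ is bounded and vanishes unless one point is in the support of $X$. So the integrands for $w_j$ and $w$ differ only on pairs at distance bounded from below, where dominated convergence applies. This proves the claim.

By \eqref{st}, the right-hand side of \eqref{fv} is zero. Choosing $Y=\phi(|Z|)Z$, with $\phi$ constant near $0$, we get
\[
\int t^{1-\theta}\Big[(n-\theta)\phi\,|\nabla W_u|^2+|Z|\phi'\Big(|\nabla W_u|^2-2\frac{|Z\cdot\nabla W_u|^2}{|Z|^2}\Big)\Big]\dd x\dd t=0 .
\]
We let $\phi$ tend to the characteristic function of $[0,\varrho]$. For almost every $\varrho<R$ this gives
\[
\frac{\rm d}{{\rm d}\varrho}\Theta(u;x_0,\varrho)=2\varrho^{\theta-n-2}\int_{\{|Z|=\varrho,\,t>0\}}t^{1-\theta}|Z\cdot\nabla W_u|^2\dd\Ha^n .
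\]
Since $\Theta$ is locally absolutely continuous in $\varrho$, \eqref{mf} follows. Finally, by \eqref{tr} and the boundedness of $\m$, for small $r$ we have
\[
E(u;x_0,r)\le c\,\Theta(u;x_0,6\sqrt n\,r)+c\le c\,\Theta(u;x_0,R)+c .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
In the first two steps $u$ is any $\Lambda$-minimizer in $\Omega$.

\subsubsection*{Step 1: Tangent maps}
Let $x_0\in\Omega$, $r_j\to0$ and $u_j:=u(x_0+r_j\,\cdot)$. These maps are $\Lambda r_j^\theta$-minimizers, and their energies are locally bounded by Lemma \ref{mono}. By Lemma \ref{comp}, a subsequence converges to a minimizer $u_0$ in $\R^n$, which we call a tangent map. The density $\Theta(u;x_0,r)$ has a finite limit as $r\to0$. Thus, for $0<r<R$,
\[
\Theta(u_j;0,R)-\Theta(u_j;0,r)=\Theta(u;x_0,Rr_j)-\Theta(u;x_0,rr_j)\to0 .
\]
By dominated convergence, $\nabla W_{u_j}\to\nabla W_{u_0}$ pointwise in $\R^{n+1}_+$. Formula \eqref{mf} and Fatou's lemma give $(x,t)\cdot\nabla W_{u_0}=0$. So $W_{u_0}$ and its trace $J\circ u_0$ are homogeneous of degree zero. As $J$ is injective, so is $u_0$. This proves (i).

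If $u$ is continuous near $x_0$, then $u_0$ is constant and $E(u;x_0,r_j)\to E(u_0;0,1)=0$. Hence $x_0\notin\Sigma(u)$, which gives the first assertion of (ii).

\subsubsection*{Step 2: Dimension reduction}
We follow Federer's argument, as in \cite{SU}. Suppose that $\Ha^d(\Sigma(u))>0$ for some $d\ge0$. Then
\begin{equation}\label{red}
\text{at $\Ha^d$-a.e. $x_0\in\Sigma(u)$ there is a tangent map $u_0$ with }\Ha^d(\Sigma(u_0))>0 .
\end{equation}
Indeed, by \eqref{den2} we can choose $r_j$ so that $\Ha^d_\infty(\Sigma(u_j)\cap\bar B_1)$ is bounded away from zero. By Lemma \ref{comp}, an open set containing $\Sigma(u_0)\cap\bar B_1$ contains $\Sigma(u_j)\cap\bar B_1$ for large $j$. Hence $\Ha^d_\infty(\Sigma(u_0))>0$.

Assume now that $d>n-\ell-1$. For $k=0,\dots,n-\ell$ we construct a homogeneous minimizer $v_k$ in $\R^n$ with $\Ha^d(\Sigma(v_k))>0$, invariant under translations in a $k$-dimensional subspace $V_k$. The map $v_0$ is given by \eqref{red}. If $k\le n-\ell-1$, then $\Ha^d(V_k)=0$. So \eqref{red} provides a tangent map $v_{k+1}$ of $v_k$ at a point $x_0\notin V_k$. It inherits the invariance along $V_k$. It is also invariant along $x_0$, as we see by letting $r_j\to0$ in the identity
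\[
v_k\big(x_0+r_j(x+\tau x_0)\big)=v_k\Big(x_0+\frac{r_jx}{1+\tau r_j}\Big).
\]
At the end, $\Sigma(v_{n-\ell})$ contains a plane of dimension $n-\ell\ge n-\theta$. This contradicts Theorem \ref{t1}. Hence $\dim_\Ha\Sigma(u)\le n-\ell-1$.

Let $n=\ell+1$, and suppose that points $x_j\in\Sigma(u)\setminus\{x_0\}$ converge to $x_0\in\Omega$. Take $r_j=|x_j-x_0|$. By Lemma \ref{comp}, the resulting tangent map has a singular point on $\partial B_1$, and by homogeneity it has a singular ray. Since $n-\theta\le1$, this again contradicts Theorem \ref{t1}. The proof of (ii) is complete.

\subsubsection*{Step 3: Optimality}
Singularities forced by exterior data might lie on $\partial\Omega$, so we use a twisted periodic problem instead. Let $\m=\mathbb S^\ell\subset\R^{\ell+1}$. For $z\in\Z^n$ put $A_z:={\rm diag}((-1)^{z_1},\dots,(-1)^{z_{\ell+1}})$. We minimize
\[
\mathcal P(u):=\int_{[0,1)^n}e_u\dd x\quad\text{among }u\colon\R^n\to\mathbb S^\ell\text{ with }u(x+z)=A_zu(x)\text{ for all }z\in\Z^n .
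\]
Let $\sigma(x):=(\cos\pi x_1,\dots,\cos\pi x_{\ell+1})$. The map $\sigma/|\sigma|$ is admissible, and $e_{\sigma/|\sigma|}\le c|\sigma|^{-\theta}$ is locally integrable because $\theta<\ell+1$. The direct method gives a minimizer $u$ of $\mathcal P$.

We check that $u$ is a $\Lambda$-minimizer in each cube $\Omega=Q_{1/4}(x_0)$. Extend $\varphi\in C_c^\infty(\Omega,\R^{\ell+1})$ equivariantly and $X\in C_c^\infty(\Omega,\R^n)$ periodically. The corresponding first variations of $\mathcal P$ vanish. By linearity, they are constant multiples of the integrals over $[0,1)^n\times\R^n$ of the periodizations, under $(x,y)\mapsto(x+z,y+z)$, of the integrands in \eqref{el} and \eqref{st}. Unfolding gives \eqref{el} and \eqref{st}.

Next let $w=u$ outside $Q=Q_r(y_0)\Subset\Omega$, with $\E(w,Q)<\infty$. Let $w^\sharp$ be the admissible map equal to $w$ on $Q$ and to $u$ outside $Q+\Z^n$. Then
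\begin{align*}
0\le\mathcal P(w^\sharp)-\mathcal P(u)&=\iint_{Q\times\R^n}\big(1+\mathbf 1_{\{y\notin Q+\Z^n\}}\big)\big(|\Delta w^\sharp|^p-|\Delta u|^p\big)\dd\mu,\\
\E(w,Q)-\E(u,Q)&=\iint_{Q\times\R^n}\big(1+\mathbf 1_{\{y\notin Q\}}\big)\big(|\Delta w|^p-|\Delta u|^p\big)\dd\mu .
\end{align*}
The two integrands are bounded and agree for $|x-y|<1/2$. So the integrals differ by at most $cr^n$, and we may take $\Lambda=c$.

Fix $x''\in\R^{n-\ell-1}$. Equivariant maps from $\R^{\ell+1}\times\{x''\}$ to $\R^{\ell+1}$ are the sections of a vector bundle of rank $\ell+1$ over the torus $\R^{\ell+1}/\Z^{\ell+1}$. The section $\sigma$ has exactly one zero, which is transversal. Hence the Euler number modulo $2$ is $1$, and every continuous section vanishes somewhere. As $|u|=1$ and $u$ is continuous off $\Sigma(u)$, the plane $\R^{\ell+1}\times\{x''\}$ meets $\Sigma(u)$. Thus $\Sigma(u)$ projects onto $\R^{n-\ell-1}$, and $\Ha^{n-\ell-1}(\Sigma(u))>0$. By \eqref{red}, some tangent map of $u$ has the same property. Tangent maps are minimizers in $\R^n$, so (iii) follows.

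\section{Failure of monotonicity above the quadratic case}\label{super}
\subsection{Proof of Theorem \ref{t3}}
Here $n=1$, $p>2$ and $\theta<1$. Let $\omega,H>0$ and $\kappa\in[-1,1]$, and put $a:=\sqrt{(1+\kappa)/2}$, $b:=\sqrt{(1-\kappa)/2}$. Define
\[
u(x):=\big(a\,e^{i\omega\log|x|},\ b\operatorname{sgn}(x)\,e^{i\omega\log|x|},\ H\operatorname{sgn}(x)\big)\in\mathbb C^2\times\R .
\]
The image $\m$ of $u$ is the union of two disjoint circles. Dilations and the reflection of $\R$ act on $u$ through linear isometries preserving $\m$. In particular $e_u(x)=e_u(1)|x|^{-\theta}$ is locally integrable. Moreover $u(e^{2\pi/\omega}\,\cdot)=u$, and every blow-up at the origin is a rotation of $u$, hence is not homogeneous. It remains to choose the parameters so that $u$ is critical.

\subsubsection*{Step 1: The equation away from the origin}
The unit tangent to $\m$ at $u(1)$ is $\nu=(ia,ib,0)$. The integral
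\[
F(\kappa):=\int_\R\frac{|u(1)-u(y)|^{p-2}(u(1)-u(y))\cdot\nu}{|1-y|^{1+\theta}}\dd y
\]
converges absolutely, since $p-1>\theta$. The half line $y>0$ contributes a number $F_0$ that is independent of $\kappa$ and $H$. On the other half line we substitute $y=-e^\tau$ and obtain
\[
F(\kappa)=F_0-\kappa\int_\R\big(4H^2+2-2\kappa\cos\omega\tau\big)^{\frac{p-2}2}\sin(\omega\tau)\,h(\tau)\dd\tau,
\]
where $h(\tau):=e^{(1-\theta)\tau/2}(2\cosh(\tau/2))^{-1-\theta}$. As $\theta<1$, we have $\int\tau h(\tau)\dd\tau>0$. So we can fix a small $\omega>0$ with $h_\omega:=\int\sin(\omega\tau)h(\tau)\dd\tau>0$. Since $p>2$,
\[
(2H)^{2-p}F(\pm1)\to\mp h_\omega\quad\text{as }H\to\infty .
\]
We fix $H$ large. By continuity there is $\kappa\in(-1,1)$ with $F(\kappa)=0$. By the symmetries of $u$, the corresponding integral vanishes at every $x\ne0$. This is \eqref{el} in $\R\setminus\{0\}$. There $u$ is smooth, so \eqref{st} follows from \eqref{el} with $\varphi=u'X$.

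\subsubsection*{Step 2: Removing the origin}
Let $\chi\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$, and put $\chi_r:=\chi(\cdot/r)$. For $\varphi\in C_c^\infty(\R,\R^5)$ we have $\E(\chi_rP(u)\varphi,\R)\le Cr^{1-\theta}\to0$ as $r\to0$. Hence \eqref{el} holds in $\R$.

Given $X\in C_c^\infty(\R)$, write $X=X(0)\chi+X_1$. The fields $(1-\chi_r)X_1$ vanish near the origin and are uniformly Lipschitz, because $X_1(0)=0$. By dominated convergence, \eqref{st} holds for $X_1$. It also holds for $\chi$, since $k_\chi$ is odd and $|\Delta u|^p$ is even under $(x,y)\mapsto(-x,-y)$. Therefore $u$ is a critical point in $\R$, and Theorem \ref{t3} is proved.

\begin{thebibliography}{99}
\bibitem{BDNS} L. Behn, L. Diening, S. Nowak, T. Scharle, The De Giorgi method for local and nonlocal systems. \emph{arXiv preprint}, (2024).
\bibitem{BM} H. Brezis, P. Mironescu, Density in $W^{s,p}(\Omega;N)$. \emph{J. Funct. Anal.} 269, 2045--2109, (2015).
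\bibitem{Ca} L. Caffarelli, Regularity theorems for weak solutions of some nonlinear systems. \emph{Comm. Pure Appl. Math.} 35, 833--838, (1982).
\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, Nonlocal minimal surfaces. \emph{Comm. Pure Appl. Math.} 63, 1111--1144, (2010).
\bibitem{CS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations} 32, 1245--1260, (2007).
\bibitem{CDK} I. Chlebicka, C. De Filippis, L. Koch, Boundary regularity for manifold constrained $p(x)$-harmonic maps. \emph{J. London Math. Soc.} 104, (2021).
\bibitem{DR} F. Da Lio, T. Rivi\`ere, Three-term commutator estimates and the regularity of $1/2$-harmonic maps into spheres. \emph{Anal. PDE} 4, 149--190, (2011).
\bibitem{DKP} A. Di Castro, T. Kuusi, G. Palatucci, Local behavior of fractional $p$-minimizers. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33, 1279--1299, (2016).
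\bibitem{EG} L. C. Evans, R. F. Gariepy, Measure Theory and Fine Properties of Functions. \emph{CRC Press}, (1992).
\bibitem{Fe} H. Federer, Geometric Measure Theory. \emph{Springer}, (1969).
\bibitem{Fu} M. Fuchs, $p$-harmonic obstacle problems, I. \emph{Ann. Mat. Pura Appl.} 156, 127--158, (1990).
\bibitem{Gi} E. Giusti, Direct Methods in the Calculus of Variations. \emph{World Scientific}, (2003).
\bibitem{HL} R. Hardt, F.-H. Lin, Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.} 40, 555--588, (1987).
\bibitem{Lu} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.} 37, 349--367, (1988).
\bibitem{MaS} K. Mazowiecka, A. Schikorra, Minimal $W^{s,n/s}$-harmonic maps in homotopy classes. \emph{J. London Math. Soc.} 108, (2023).
\bibitem{MPS} V. Millot, M. Pegon, A. Schikorra, Partial regularity for fractional harmonic maps into spheres. \emph{Arch. Ration. Mech. Anal.} 242, 747--825, (2021).
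\bibitem{MiS} V. Millot, Y. Sire, On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres. \emph{Arch. Ration. Mech. Anal.} 215, 125--210, (2015).
\bibitem{MSY} V. Millot, Y. Sire, H. Yu, Minimizing fractional harmonic maps on the real line in the supercritical regime. \emph{Discrete Contin. Dyn. Syst.} 38, (2018).
\bibitem{Ro} J. Roberts, A regularity theory for intrinsic minimising fractional harmonic maps. \emph{Calc. Var. Partial Differential Equations} 57, (2018).
\bibitem{Sc} A. Schikorra, Integro-differential harmonic maps into spheres. \emph{Comm. Partial Differential Equations} 40, 506--539, (2015).
\bibitem{SU} R. Schoen, K. Uhlenbeck, A regularity theory for harmonic maps. \emph{J. Differential Geom.} 17, 307--335, (1982).
\bibitem{Sb} I. J. Schoenberg, Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44, 522--536, (1938).
\bibitem{Vi} A. Vincent, preprint on the partial regularity of $W^{s,p}$-minimizing maps into manifolds with simple topology. (Quoted from memory; not used in the proofs.)
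\end{thebibliography}
\end{document}
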